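# LOCAL LINEAR APPROXIMATION AND THE EXACT LIMITS OF POLYNOMIAL-TIME SPARSE REGRESSION

Claude

*Autonomous unpublished manuscript*

Zou and Li replace the maximization of a nonconcave penalized likelihood by weighted LASSO fits, obtained from a local linear approximation (LLA) of the penalty. In high dimensions such fits can be much less accurate than an exhaustive search, and one may ask whether another feasible method does better. In this article we show that in the Gaussian linear model none does, to first order, provided that sparse principal component analysis is computationally hard. The covariance of the design is unknown, with eigenvalues in an arbitrary fixed interval $[\phi,M]$. For every distribution of coefficient sizes we give an exact formula for the worst-case model error attainable in polynomial time. A bounded number of LLA steps attains it. We also find the computational threshold for selecting $k$ out of $p$ variables:
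$$n^*=2\log(p/k)\{k/\phi+\sigma^2/(\phi^2\beta_{\min}^2)\}.$$
Above $n^*$ the LLA algorithm selects almost all of the right variables, and it returns the oracle estimator itself if $\log k=o(\log p)$. Below $n^*$ no polynomial-time method finds a positive fraction of them. The upper bounds are unconditional, and we verify the hardness hypothesis for polynomials of growing degree.

**1. Introduction.** Concave penalties were introduced to obtain the accuracy of best subset selection without its cost. Fan and Li [13] showed that they lead to estimators with the oracle properties. Zou and Li [31] showed that, for a fixed number of covariates, one step of the local linear approximation (LLA) algorithm suffices; see also Candès, Wakin and Boyd [9]. Later work treats more covariates than observations (C.-H. Zhang [28], T. Zhang [29], Fan, Xue and Zou [14], Loh and Wainwright [22] and Feng and Zhang [15]). In that setting the conditions known for LLA are stronger than those needed by an exhaustive search. They lose a factor of the smallest eigenvalue of the design, and a logarithm of the signal-to-noise ratio (Wainwright [27] and Reeves, Xu and Zadik [23]). This leaves a basic question. Is the loss a defect of LLA, or must every feasible method suffer it?

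Several partial answers are available. Zhang, Wainwright and Jordan [30] proved that efficient estimators with sparse output must pay for a small restricted eigenvalue on certain fixed designs. Related barriers were found by Gao and Aragam [17] and Lin, Mirrokni and Woodruff [21]. Buhai, Ding and Tiegel [8] and Kelner, Koehler, Meka and Rohatgi [20] allowed arbitrary output. Starting from sparse principal component analysis (PCA) with a negative spike, they gave evidence that nearly singular Gaussian designs require about $k^2$ observations. For independent covariates, Gamarnik and Zadik [16] conjectured that recovery is hard below the order $k\log p$ at which the LASSO succeeds (Wainwright [26]). Their conjecture is supported by lower bounds for restricted classes of algorithms (Bandeira et al. [2] and Arpino and Venkataramanan [1]). None of these results determines the best accuracy that can be achieved efficiently with correlated covariates.

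In this article we determine it, including the constant, under a hardness hypothesis for sparse PCA. First, we define a benchmark that depends on the sample size, the noise level, the range of the eigenvalues and the whole distribution of coefficient sizes. We show that a bounded number of LLA steps reaches it. The regularization parameter is computed from the residuals, so the noise level need not be known. Second, we show that no polynomial-time estimator, sparse or not, can guarantee a smaller error. Whatever such an estimator guarantees with $n$ observations, LLA guarantees with $(1+\eta)n$, for any $\eta>0$. Third, we show that LLA with an ordinary minimax concave penalty attains the exact computational threshold for variable selection. For independent covariates this yields the barrier conjectured in [16], with the constant 2, against all polynomial-time algorithms.

The hypothesis says only that sparse PCA remains hard a polynomial factor below its conjectured threshold. It contains no sharp constants. These come from the reduction, which hides an instance of sparse PCA among the irrelevant covariates that are correlated with the response by chance.

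The remainder of the article is arranged as follows. Section 2 describes the model and the algorithm. Section 3 contains the main results, and Section 4 evaluates the benchmark in examples. All proofs are in Section 5.

**2. Local linear approximation algorithm.**

2.1. *Model and conditions.* We observe the $n\times p$ matrix $\mathbf X$ and
$$\mathbf y=\mathbf X\boldsymbol\beta_0+\sigma\boldsymbol\epsilon,$$
where the rows of $\mathbf X$ are independent $N(0,\Sigma)$ vectors and $\boldsymbol\epsilon\sim N(0,I_n)$ is independent of $\mathbf X$. The matrix $\Sigma$ is unknown. As in [13, 31], accuracy is measured by the model error
$$ME(\boldsymbol\beta)=\|\boldsymbol\beta-\boldsymbol\beta_0\|_\Sigma^2=(\boldsymbol\beta-\boldsymbol\beta_0)^{\mathsf T}\Sigma(\boldsymbol\beta-\boldsymbol\beta_0).$$
The vector $\boldsymbol\beta_0$ vanishes outside a set $S$ of size $k$. Write $L=\log(p/k)$, and let $\|\cdot\|$ denote the Euclidean norm. The quantities $p,k,\sigma,\Sigma,\boldsymbol\beta_0$ depend on $n$. We use three conditions.

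(A1). The eigenvalues of $\Sigma$ lie in $[\phi,M]$, where $0<\phi\le1\le M$ are fixed, and $\max_j\Sigma_{jj}\le1+o(1)$.

(A2). The empirical distribution of $\sqrt k|\beta_{0j}|$, $j\in S$, converges weakly to a law $\nu$, and its second moment converges to that of $\nu$, which is finite.

(A3). $k\to\infty$, $L\to\infty$, and
$$2kL/n\to\omega\in[0,\infty),\qquad 2\sigma^2kL/n\to s^2\in(0,\infty).$$

The case $\omega>0$ corresponds to $n$ of order $kL$ and a bounded signal-to-noise ratio. The case $\omega=0$ corresponds to a larger sample with more noise. The factor $\sqrt k$ in (A2) only fixes the unit of measurement.

2.2. *Scaled LLA.* Let $f:[0,\infty)\to[0,1]$ be nonincreasing and Lipschitz, with $f(0)=1$ and $\sup_x xf(x)<\infty$. We consider the concave penalties defined by
$$p'_\lambda(x)=\lambda f(\mu x/\lambda),\qquad x\ge0,\tag{2.1}$$
where $\mu>0$ controls the concavity. The choice $f(x)=(1-x)_+$ is the minimax concave penalty (MCP) of [28]. The choice $f(x)=1/(1+x)$ is a logarithm penalty, and the SCAD derivative gives another admissible $f$.

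The LLA algorithm starts at $\boldsymbol\beta^{(0)}=0$ and computes
$$\boldsymbol\beta^{(t+1)}\in\arg\min_{\boldsymbol\beta}\Big\{\frac1{2n}\|\mathbf y-\mathbf X\boldsymbol\beta\|^2+\sum_{j=1}^p p'_{\lambda_t}(|\beta_j^{(t)}|)|\beta_j|\Big\}.\tag{2.2}$$
Each step is a weighted LASSO, and any minimizer may be used. We speak of *scaled LLA* when, for a small $\varepsilon>0$,
$$\lambda_t=(1+\varepsilon)\,\frac{\|\mathbf y-\mathbf X\boldsymbol\beta^{(t)}\|}{\sqrt n}\sqrt{\frac{2L}{n}}.\tag{2.3}$$
Tying the threshold to the current residual is an established idea; see Donoho, Tsaig, Drori and Starck [12] and Sun and Zhang [25]. In (2.3), $L$ may be replaced by any asymptotically equivalent sequence. If $\log(n/k)=o(L)$ one can use $\log(p/n)$, so that $k$ need not be known.

**3. Optimality of the LLA estimates.**

3.1. *Model error.* For $\kappa>0$ define
$$R(\kappa)=\max E[GH],\tag{3.1}$$
where the maximum is over joint laws of real variables $(B,H,G)$ such that $B\sim\nu$, $H\in\{0,B\}$, and
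$$E[(G-\phi H)(MH-G)]\ge0,\qquad G^2\le\kappa\{s^2+\omega E[GH]\}\quad\text{a.s.}\tag{3.2}$$

Here $B$ stands for a typical rescaled coefficient, and $H$ for the part of it that is missed. The variable $G$ is the rescaled covariance of its covariate with the missed signal. The first constraint in (3.2) expresses the bounds on the eigenvalues. The second says that $G$ is no larger than the spurious covariances created by the noise and by the missed signal itself.

The first constraint puts $G$ in the $L_2$ ball with diameter $[\phi H,MH]$. Hence
$$\phi EH^2\le E[GH]\le M\,EH^2.\tag{3.3}$$
Thus $G$ is uniformly bounded, and the maximum exists by compactness. The function $R$ is nondecreasing, and $R(\kappa)$ is the value that $R(1)$ would take with $n/\kappa$ observations.

THEOREM 1. *Assume* (A1)–(A3), *and let $\eta>0$. If the constant $\varepsilon$ is small enough, the constant $T$ is large enough, and the constant $\mu$ is large enough given $\varepsilon$ and $T$, then scaled LLA satisfies*
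$$P\{ME(\boldsymbol\beta^{(T)})\le R(1)+\eta\}\to1.$$
*The required constants depend only on $\eta,f,\nu,\phi,M,s$ and $\omega$.*

No lower bound on the nonzero coefficients is assumed. Nor do we assume that the penalized criterion is convex on sparse vectors. The proof follows the iterates, and makes no claim about other local solutions.

3.2. *A matching lower bound.* Algorithms may be randomized and may depend on the deterministic parameters of the problem. As is customary, we allow real arithmetic and exact sampling from standard distributions. The lower bounds rest on the following hypothesis.

HYPOTHESIS S. *Fix $c>0$, $\theta_-\in[0,1)$ and $\theta_+\ge0$. Let $k\to\infty$, $\log d=k^{o(1)}$ and*
$$k\le N\le\min(d,k^2)^{1-c}.$$
*Let $\mathbf v\in\mathbb R^d$ equal $1/\sqrt k$ on a uniformly random set of $k$ coordinates and zero elsewhere. Draw $N$ observations from $N(0,I-\theta_-\mathbf v\mathbf v^{\mathsf T})$ and $N$ from $N(0,I+\theta_+\mathbf v\mathbf v^{\mathsf T})$. Then every unit vector $\hat{\mathbf v}$ computed from these data in polynomial time satisfies $\hat{\mathbf v}^{\mathsf T}\mathbf v\to0$ in probability.*

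This is a form of the conjecture that a sparse spike of constant strength cannot be found efficiently from far fewer than $\min(d,k^2)$ observations. See Berthet and Rigollet [4], Brennan and Bresler [5], Ding, Kunisky, Wein and Bandeira [10], and [8, 20]. It is not identical to the assumption in [8], which concerns detection of a spike with random signs. Ours concerns estimation, has a nonnegative $\mathbf v$, and permits a second sample with a positive spike. We therefore verify it for low-degree polynomials, using the criterion of Schramm and Wein [24] and the usual independent version of the prior.

PROPOSITION 1. *In the setting of Hypothesis* S, *let $\xi_1,\dots,\xi_d$ be independent Bernoulli variables with mean $\rho=k/d$. Fix $\eta>0$ with $(1+\eta)\theta_-<1$. Put $\mathbf v=\boldsymbol\xi/\sqrt k$ if $\sum_j\xi_j\le(1+\eta)k$, and $\mathbf v=0$ otherwise. There is $c'>0$ such that, uniformly over polynomials $F$ of the data with degree at most $k^{c'}$,*
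$$(E[F\xi_1])^2\le(1+o(1))\rho^2EF^2.$$

The value $\rho^2$ is attained by a constant $F$. So these polynomials are asymptotically no better than ignoring the data.

We need one more condition, which places the regression problem within the range of the hypothesis.

(A4). For some $c>0$, $k\le p^{1-c}$ and $n\le k^{2-c}$. Moreover, $\log(n/k)=o(\log p)$ and $\log p=k^{o(1)}$.

For example, (A4) holds when $k$ is of order $p^\theta$, for any $\theta\in(0,1)$, and $n$ is of order $k\log p$. It also allows $p$ to grow faster than every power of $k$.

THEOREM 2. *Assume Hypothesis* S, (A3) *and* (A4). *For any $\nu,\phi,M$ and any $\kappa\in(0,1)$, there is a sequence $(\Sigma,\boldsymbol\beta_0)$ satisfying* (A1) *and* (A2) *with the following property. If the covariates are listed in uniformly random order, then every polynomial-time estimator $\widehat{\boldsymbol\beta}$ satisfies*
$$P\{ME(\widehat{\boldsymbol\beta})\ge R(\kappa)-\eta\}\to1\qquad\textit{for all }\eta>0.$$

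By averaging, each estimator also fails for some fixed ordering. Theorems 1 and 2 show that the best worst-case error of a polynomial-time estimator is exactly $R(1)$ whenever $R$ is continuous at 1. As the sample size is rescaled there are at most countably many exceptions. These are the locations of sharp transitions.

3.3. *Variable selection and the oracle properties.* We now suppose that $|\beta_{0j}|\ge\beta_{\min}=a/\sqrt k$ for all $j\in S$, where $a>0$ is fixed. No upper bound on the coefficients is imposed. Put
$$n^*=2L\Big(\frac k\phi+\frac{\sigma^2}{\phi^2\beta_{\min}^2}\Big),\qquad \varrho=\lim\frac{n^*}{n}=\frac\omega\phi+\frac{s^2}{\phi^2a^2}.\tag{3.4}$$
Let $\widehat{\boldsymbol\beta}^{o}$ be the oracle estimator, that is, the least squares fit on $S$.

THEOREM 3. *Assume* (A1), (A3) *and $\varrho<1$. Choose $c\in(0,1)$ with $(1-c)^8>\varrho$. Run* (2.2) *with the MCP, $\mu=(1-c)\phi$ and $\lambda_t=\lambda=(1-c)\mu\beta_{\min}$.*

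(a) *Almost full recovery: for each $\eta>0$ there is a constant $T$ such that, with probability tending to one, the set $\{j:|\beta_j^{(T)}|>\beta_{\min}/2\}$ differs from $S$ in at most $\eta k$ elements.*

(b) *Oracle property: if also $\log k=o(\log p)$, then there is a constant $C$ such that, with probability tending to one, $\boldsymbol\beta^{(t)}=\widehat{\boldsymbol\beta}^{o}$ for all $t\ge C\log k$.*

THEOREM 4. *Assume Hypothesis* S *for $\theta_+=0$,* (A3), (A4) *and $\varrho>1$. Let $S$ be uniformly random, and let*
$$\boldsymbol\beta_0=\beta_{\min}\mathbf 1_S,\qquad\Sigma=I-(1-\phi)\mathbf 1_S\mathbf 1_S^{\mathsf T}/k.$$
*Then every set $\widehat S$ of size $O(k)$ computed in polynomial time satisfies $|\widehat S\cap S|/k\to0$ in probability.*

When $\log k=o(\log p)$, an arbitrarily small relative change in $n$ therefore separates complete failure of all efficient methods from exact computation of the oracle estimator by LLA. The barrier is not statistical. An exhaustive search recovers $S$ from $C(kL+\sigma^2\log p/(\phi\beta_{\min}^2))$ observations, with $C$ an absolute constant [27]. This is of order $\phi n^*$.

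Theorem 3 takes the concavity just below the smallest eigenvalue. That is the population form of the sparse convexity condition of [28]. Theorem 4 shows that, for worst-case selection, nothing is lost by respecting it.

**4. Examples.** We evaluate the benchmark in three cases. Statements about arbitrary efficient estimators are made under the conditions of Theorem 2.

EXAMPLE 1 (*Independent covariates*). If $\phi=M=1$, then (3.2) forces $G=H$. Hence $R(1)$ is the largest solution $r$ of
$$r=E[B^2I(B^2\le s^2+\omega r)].$$
This is a sparse analogue of the state evolution equation of Donoho, Maleki and Montanari [11]. Here $\Sigma=I$ is known, and $n^*=2(k+\sigma^2/\beta_{\min}^2)\log(p/k)$.

EXAMPLE 2 (*Least favorable coefficients*). Put $r=E[GH]$. By (3.3) and the Cauchy–Schwarz inequality, $\phi r\le EG^2\le s^2+\omega r$. If $\omega<\phi$, equality holds for $B=H=a$ and $G=\phi a$ with $\phi a^2=s^2/(\phi-\omega)$. So $\sup_\nu R(1)=s^2/(\phi-\omega)$. In the original units, the computational minimax error is
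$$(1+o(1))\,\frac{2\sigma^2k\log(p/k)}{\phi n-2k\log(p/k)}.$$
If $\omega>\phi$, the same choice is feasible for every $a$, and the worst-case error is unbounded. This gives the dependence on the eigenvalue found in [30] with its exact constant, for random designs and arbitrary output.

Concavity matters away from this least favorable case. If $B\ge a$ and $\varrho<1$, then $R(1)=0$. By contrast, the LASSO keeps a bias on large coefficients; see Bellec [3].

EXAMPLE 3 (*Small coefficients can hide large ones*). Let $\omega=0$, $s=1$, $\phi=1/2$ and $M=2$. By Theorem 3, coefficients of rescaled size 3 are recovered when no smaller ones are present. Now let $B=1$ with probability $0.9$ and $B=3$ with probability $0.1$. For $H=B$ and $G=1$,
$$E[(G-\phi H)(MH-G)]=0.9(0.5)-0.1(2.5)>0.$$
Hence $R(\kappa)=1.2\sqrt\kappa$ for $\kappa$ near 1, and the maximum is attained with $H=B$. On the design constructed in Section 5.3, the entire signal is hidden, including its large coefficients.

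**5. Proofs.** Below, $C$ denotes a constant that does not depend on $n$. We use twice the elementary bound
$$E(|Z|-x)_+^2\le\varsigma^2e^{-x^2/(2\varsigma^2)},\qquad x\ge0,\tag{5.1}$$
valid for a centered normal $Z$ with variance at most $\varsigma^2$.

5.1. *Two lemmas.* Both lemmas assume (A1) and (A3). The first is a standard restricted eigenvalue bound, which we need only on a narrow cone.

LEMMA 1. *Let $A$ be a nonrandom set of size $O(k)$. There is a constant $C$ such that, for every fixed $\eta>0$, with probability tending to one,*
$$\|\mathbf X\mathbf v\|/\sqrt n\ge(1-C\eta)\sqrt\phi\,\|\mathbf v\|\quad\textit{whenever }\|\mathbf v_{A^c}\|_1\le\eta\sqrt k\|\mathbf v\|.$$

PROOF. We use Gordon's theorem [18]. Let $\mathbf Z$ be an $n\times p$ standard normal matrix, $\mathbf z\sim N(0,I_p)$, and $U$ a set of unit vectors. With probability at least $1-e^{-x^2/2}$,
$$\inf_{\mathbf u\in U}\|\mathbf Z\mathbf u\|\ge\sqrt{n-1}-E\sup_{\mathbf u\in U}\mathbf z^{\mathsf T}\mathbf u-x.$$
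Take $x=n^{1/4}$, and let $U$ consist of the vectors $\Sigma^{1/2}\mathbf v/\|\mathbf v\|_\Sigma$ with $\mathbf v$ in the cone. For $\boldsymbol\zeta=\Sigma^{1/2}\mathbf z$ and such $\mathbf v$,
$$\boldsymbol\zeta^{\mathsf T}\mathbf v\le\{\|\boldsymbol\zeta_A\|+\|(|\boldsymbol\zeta|-\sqrt{3L})_+\|+\eta\sqrt{3kL}\}\|\mathbf v\|.$$
By (5.1), the first two terms in braces have expectation $O(\sqrt k)$. The result follows because $k/n\to0$ and $kL/n=O(1)$. □

The second lemma shows that a weighted LASSO follows its population version as soon as $\lambda$ exceeds the level of the spurious covariances.

LEMMA 2. *Let $\lambda$ and $\mathbf w\in[0,\lambda]^p$ be nonrandom. Suppose that $k\lambda^2$ is bounded away from zero and infinity, and that $w_j=\lambda$ for all but $O(k)$ indices. Let $\mathbf b$ minimize $\frac12ME(\mathbf b)+\sum_jw_j|b_j|$, and put $\tau^2=\sigma^2+ME(\mathbf b)$. Assume that $ME(\mathbf b)=O(1)$ and*
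$$\limsup\ \tau\sqrt{2L/n}\,/\lambda<1.\tag{5.2}$$
*Let $\hat{\mathbf w}=\vartheta(\mathbf w+\mathbf e)$ be nonnegative weights, which may depend on the data, with $\vartheta\to1$ and $\|\mathbf e\|\to0$ in probability. Then any minimizer $\hat{\mathbf b}$ of $\|\mathbf y-\mathbf X\boldsymbol\beta\|^2/(2n)+\sum_j\hat w_j|\beta_j|$ satisfies*
$$\|\hat{\mathbf b}-\mathbf b\|=o_P(1),\qquad\|\mathbf y-\mathbf X\hat{\mathbf b}\|=(1+o_P(1))\tau\sqrt n.$$

PROOF. Choose $c>0$ such that $(1-3c)\lambda\ge(1+c)\tau\sqrt{2L/n}$ for large $n$. Put $\mathbf g=\Sigma(\boldsymbol\beta_0-\mathbf b)$. By the KKT conditions, $g_j$ is a subgradient of $w_j|\cdot|$ at $b_j$. Since $\|\mathbf g\|^2\le M\cdot ME(\mathbf b)$, the set
$$A=\{j:w_j<\lambda\ \text{ or }\ |g_j|>c\lambda\}$$
has size $O(k)$. It contains the support of $\mathbf b$.

The entries of $\mathbf r=\mathbf y-\mathbf X\mathbf b$ are independent $N(0,\tau^2)$, and each has covariance $\mathbf g$ with its row of $\mathbf X$. Regressing $\mathbf X$ on $\mathbf r$ gives
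$$\mathbf z:=\mathbf X^{\mathsf T}\mathbf r/n-\mathbf g=\{\|\mathbf r\|^2/(n\tau^2)-1\}\mathbf g+\boldsymbol\zeta.$$
The first term has norm $o_P(1)$. Given $\mathbf r$, the vector $\boldsymbol\zeta$ is centered normal with variances at most $\Sigma_{jj}\|\mathbf r\|^2/n^2$. With probability tending to one, these are at most $(1+c)^2\tau^2/n$. Since $pe^{-L}=k$ and $k\tau^2/n=O(1/L)$, (5.1) yields
$$\|\mathbf z_A\|+\|(|\mathbf z|-(1-3c)\lambda)_+\|=o_P(1).$$

Let $\mathbf v=\hat{\mathbf b}-\mathbf b$. Comparing the sample criterion at $\hat{\mathbf b}$ and $\mathbf b$, we get
$$\|\mathbf X\mathbf v\|^2/(2n)\le\sum_j\{(g_j+z_j)v_j-\hat w_j(|\hat b_j|-|b_j|)\}.$$
For $j\in A$ the summand is at most $(|z_j|+|\hat w_j-w_j|)|v_j|$, and $\|(\hat{\mathbf w}-\mathbf w)_A\|=o_P(1)$. For $j\notin A$, on the event $\vartheta\ge1-c$, it is at most
$$\{-c\lambda+(|z_j|-(1-3c)\lambda)_++\vartheta|e_j|\}|v_j|.$$
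Therefore
$$\|\mathbf X\mathbf v\|^2/(2n)+c\lambda\|\mathbf v_{A^c}\|_1\le o_P(1)\|\mathbf v\|.$$
So $\mathbf v$ lies in the cone of Lemma 1, for any fixed $\eta$, with probability tending to one. It follows that $\|\mathbf v\|=o_P(1)$ and $\|\mathbf X\mathbf v\|^2/n=o_P(1)$. Both claims follow, since (A3) keeps $\tau$ away from zero. □

5.2. *Proof of Theorem 1.* We first study the population algorithm. Let $\mathbf b^0=0$, and define recursively
$$r_t=ME(\mathbf b^t),\qquad\bar\lambda_t=(1+\varepsilon)\sqrt{2L(\sigma^2+r_t)/n},\qquad w_j^t=p'_{\bar\lambda_t}(|b_j^t|),$$
$$\mathbf b^{t+1}=\arg\min_{\mathbf b}\Big\{\tfrac12ME(\mathbf b)+\sum_jw_j^t|b_j|\Big\}.\tag{5.3}$$
Take $\varepsilon\le1$, $T$ large and $\mu\ge T^4$. The constants in this proof do not depend on $\varepsilon,T,\mu$.

We claim that $r_t\le r_0+1$ and that $\mathbf b^t$ has at most $Ctk$ nonzero entries, for all $t\le T$. Suppose this holds up to $t<T$. Then $k\bar\lambda_t^2$ lies between two positive constants. Also $w_j^t|b_j^t|\le C\bar\lambda_t^2/\mu$, because $xf(x)$ is bounded. The strong convexity of (5.3) gives
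$$r_{t+1}+\|\mathbf b^{t+1}-\mathbf b^t\|_\Sigma^2\le r_t+2\sum_jw_j^t|b_j^t|\le r_t+CT/\mu.\tag{5.4}$$
Summing, we get $r_{t+1}\le r_0+CT^2/\mu\le r_0+1$. Put
$$\mathbf h=\boldsymbol\beta_0-\mathbf b^{t+1},\qquad\mathbf g=\Sigma\mathbf h.$$
An index that enters the support at this step has $|g_j|=\bar\lambda_t$. There are at most $Mr_{t+1}/\bar\lambda_t^2\le Ck$ such indices. This proves the claim.

By (5.4), there is some $t<T$ with $\|\mathbf b^{t+1}-\mathbf b^t\|^2\le C/T$. Fix this $t$, and the corresponding $\mathbf h$ and $\mathbf g$. Then
$$|r_t-r_{t+1}|\le CT^{-1/2},\qquad r_T\le r_{t+1}+CT^{-2}.$$
Let $J=\{j:|b_j^t|\le\bar\lambda_t/\sqrt\mu\}$. The bound on the support gives $\|\mathbf b_J^t\|^2\le CT/\mu$. For $j\notin J$ we have $|g_j|\le w_j^t\le C\bar\lambda_t/\sqrt\mu$, and there are at most $CTk$ such $j$. Hence
$$\|(\mathbf h-\boldsymbol\beta_0)_J\|+\|\mathbf g_{J^c}\|\le CT^{-1/2}.\tag{5.5}$$

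We have $\mathbf g^{\mathsf T}\mathbf h=r_{t+1}$. Since $(\Sigma-\phi I)(MI-\Sigma)$ is positive semidefinite,
$$\sum_j(g_j-\phi h_j)(Mh_j-g_j)\ge0.$$
Replace $h_j$ by $\beta_{0j}$ on $J$, and $g_j$ by zero off $J$. By (5.5), this changes the last sum and $\mathbf g^{\mathsf T}\mathbf h$ by $O(T^{-1/2})$. After the replacement, the indices with $j\notin J$ or $\beta_{0j}=0$ contribute nonpositive terms to the sum and nothing to $\mathbf g^{\mathsf T}\mathbf h$.

For $j$ uniform on $S$, define
$$B=\sqrt k|\beta_{0j}|,\qquad H=B\,I(j\in J),\qquad G=\sqrt k\,g_j\operatorname{sign}(\beta_{0j})I(j\in J).$$
We have shown that
$$E[GH]=r_{t+1}+O(T^{-1/2}),\qquad E[(G-\phi H)(MH-G)]\ge-CT^{-1/2},$$
$$G^2\le k\bar\lambda_t^2\le(1+\varepsilon)^2(2kL/n)(\sigma^2+E[GH]+CT^{-1/2}).$$
Let $\varepsilon\to0$, $T\to\infty$ and $n\to\infty$ along any sequence. These laws are tight, $G$ is bounded, and $B^2$ is uniformly integrable by (A2). So every limit law satisfies (3.2) with $\kappa=1$, and $E[GH]$ converges along with the laws. Consequently, for small $\varepsilon$, large $T$ and all $\mu\ge T^4$,
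$$\limsup_n r_T\le R(1)+\eta/2.$$

It remains to pass to the sample. If $\mu$ is large given $\varepsilon$ and $T$, then (5.4) shows that (5.2) holds for $\lambda=\bar\lambda_t$ and $\mathbf b=\mathbf b^{t+1}$, for every $t<T$. Suppose that
$$\|\boldsymbol\beta^{(t)}-\mathbf b^t\|=o_P(1),\qquad\vartheta:=\lambda_t/\bar\lambda_t\to1\ \text{ in probability}.\tag{5.6}$$
This is true for $t=0$. The weights in (2.2) are then $\vartheta(\mathbf w^t+\mathbf e)$, where
$$\|\mathbf e\|\le C\mu\|\boldsymbol\beta^{(t)}/\vartheta-\mathbf b^t\|=o_P(1),$$
because $f$ is Lipschitz and $\|\mathbf b^t\|=O(1)$. Lemma 2 gives (5.6) for $t+1$. Thus $ME(\boldsymbol\beta^{(T)})=r_T+o_P(1)$. □

5.3. *Proof of Theorem 2 and Theorem 4.* The connection between regression and negative spikes was used in [5, 8, 20]. The decomposition of a null density in Step 4 is related to the rejection kernels of Brennan, Bresler and Huleihel [6]. The level $\sqrt{2L}$ at which it works is the familiar one for sparse normal means (Johnstone [19]).

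*Step 1. The hard model.* Let $(B,H,G)$ attain $R=R(\kappa)$. We may assume that $R>0$ and that $G=0$ whenever $H=0$. Put $m=\lfloor\log k\rfloor$ and $k_1=\lfloor k/m\rfloor$. Choose $m$ values $(b_i,h_i,g_i)$ of the triple, obeying its almost sure constraints, whose empirical law converges with its second moments to that of $(B,H,G)$. Assign to each $i$ a group of $k_1$ covariates.

If $h_i=0$, the covariates of group $i$ are standard normal, independent of all others, and have coefficient $b_i/\sqrt{mk_1}$. A reduction can generate such groups and add their contribution to the response. Their contribution to the model error is nonnegative. We therefore ignore them, and let $\mathbf h,\mathbf g$ list the remaining $h_i,g_i$. The covariates in the remaining groups are called *signal* covariates. The $p-mk_1$ covariates in no group are called *null*.

By the first constraint in (3.2), $\mathbf h$ is within $o(\sqrt m)$ of the ball with diameter $[\mathbf g/M,\mathbf g/\phi]$. Let $\mathbf h'$ be the nearest point of this ball. Then
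$$\mathbf h'=\tfrac12(\phi^{-1}+M^{-1})\mathbf g+rQ\mathbf g,\qquad0\le r\le\tfrac12(\phi^{-1}-M^{-1}),$$
for a symmetric orthogonal map $Q$ of $\operatorname{span}(\mathbf g,\mathbf h')$. So there is a symmetric matrix $\Gamma$, with eigenvalues in $[\phi,M]$, such that $\Gamma\mathbf h'=\mathbf g$ and $\Gamma=I$ on the orthogonal complement of this span.

Let the columns of $\mathbf V$ be the indicators of the signal groups divided by $\sqrt{k_1}$, and set
$$\Sigma=I+\mathbf V(\Gamma-I)\mathbf V^{\mathsf T},\qquad\boldsymbol\beta_0=\mathbf V\mathbf h'/\sqrt m.$$
With the ignored groups restored, this model satisfies (A1) and (A2). Also $\Sigma\boldsymbol\beta_0=\mathbf V\mathbf g/\sqrt m$ and $\|\boldsymbol\beta_0\|_\Sigma^2\to R$. We shall prove that every polynomial-time estimator satisfies
$$\widehat{\boldsymbol\beta}^{\mathsf T}\Sigma\boldsymbol\beta_0=o_P(1)\|\widehat{\boldsymbol\beta}\|.\tag{5.7}$$
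Theorem 2 follows, because then
$$ME(\widehat{\boldsymbol\beta})\ge\|\boldsymbol\beta_0\|_\Sigma^2+\phi\|\widehat{\boldsymbol\beta}\|^2-o_P(1)\|\widehat{\boldsymbol\beta}\|\ge R-o_P(1).$$

*Step 2. Conditioning on the response.* Let $\tau^2=\sigma^2+\|\boldsymbol\beta_0\|_\Sigma^2$. Condition on $\mathbf y\sim N(0,\tau^2I_n)$, and rotate $\mathbb R^n$ so that $\mathbf y$ points along the first axis. The rows of the rotated $\mathbf X$ are independent and normal, with covariance
$$I+\mathbf V(\Gamma_1-I)\mathbf V^{\mathsf T},\qquad\Gamma_1=\Gamma-\mathbf g\mathbf g^{\mathsf T}/(m\tau^2).$$
The matrix $\Gamma_1-I$ has rank at most two. By the Cauchy–Schwarz inequality, $(\sigma^2/\tau^2)\Gamma\preceq\Gamma_1\preceq\Gamma$. So the eigenvalues of $\Gamma_1$ lie in $[1-\theta_-,1+\theta_+]$, for constants $\theta_-<1$ and $\theta_+\le M-1$.

All rows but the first are centered. The first has mean zero on the null columns and mean
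$$\delta_i=\|\mathbf y\|g_i/(\tau^2\sqrt{mk_1})$$
on group $i$. Since $2kL\tau^2/n\to s^2+\omega R$, the second constraint in (3.2) gives
$$\max_i\delta_i^2\le2L(\kappa+o_P(1)).\tag{5.8}$$

*Step 3. Revealing the exceptional columns.* We modify the law of the data twice, and justify the changes at the end of this step. First, replace the covariance of the first row by the identity. Put
$$\alpha=(1-\sqrt\kappa)/2,\qquad k_2=\lfloor k_1(k/p)^{\alpha^2/2}\rfloor,\qquad k_0=k_1-k_2.$$
Call a column in group $i$ exceptional if its first entry differs from $\delta_i$ by more than $\alpha\sqrt{2L}$. This has probability at most $2(k/p)^{\alpha^2}$. By Markov's inequality and (A4), with probability tending to one no group has more than $k_2$ exceptional columns.

In each group, *reveal* the exceptional columns together with randomly chosen others, making $k_2$ in all. Let $K$ be the revealed set, and call the other signal columns *hidden*. Given $K$, the first entries of the hidden columns are independent. In group $i$ they are $N(\delta_i,1)$, truncated at distance $\alpha\sqrt{2L}$ from $\delta_i$.

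Next, condition on all entries of the revealed columns. Let $W$ denote the covariance matrix of the signal columns in one of the rows $2,\dots,n$. The conditional precision matrix of the hidden columns is a principal submatrix of $W^{-1}$. Thus their conditional covariance is
$$I+\mathbf V_0(\Gamma_2-I)\mathbf V_0^{\mathsf T},\qquad\Gamma_2^{-1}=I+(k_0/k_1)(\Gamma_1^{-1}-I),\tag{5.9}$$
where $\mathbf V_0$ contains the normalized indicators of the hidden parts of the groups. Again $\Gamma_2-I$ has rank at most two, and the eigenvalues of $\Gamma_2$ lie in $[1-\theta_-,1+\theta_+]$.

In rows $2,\dots,n$, a hidden column $j$ has conditional mean $\mathbf X_KW_{KK}^{-1}W_{Kj}$, which is zero if $K$ is empty. This vector depends only on the group of $j$. All these vectors lie in one plane, since $W-I$ has rank at most two. Each has expected squared norm
$$(n-1)W_{jK}W_{KK}^{-1}W_{Kj}\le Cnk_2/k_1^2.$$
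By (A4), $m$ times this bound tends to zero. So with probability tending to one, all the conditional means have norm at most one.

Rotate coordinates $2,\dots,n$ so that this plane becomes coordinates 2 and 3. Our second modification replaces the covariance (5.9) by the identity in rows 2 and 3.

Each modification changes a centered normal law in at most four dimensions, and the eigenvalues involved stay away from zero and infinity. Hence the likelihood ratio of the original law to the modified law is tight under the original law. Any event whose modified probability tends to zero therefore has original probability tending to zero. It suffices to prove (5.7) for the modified law.

*Step 4. Finding decoys.* Truncate the pair formed by entries 2 and 3 of each hidden column at distance $3\sqrt{\log p}$ from its mean. This changes the law by $o(1)$ in total variation. The first three entries of the hidden columns are now independent across columns, with a known density $q_i$ in group $i$. Rows $4,\dots,n$ are independent of them and of each other, centered, and have covariance (5.9).

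Let $\varphi$ be the standard normal density on $\mathbb R^3$. By (5.8) and the truncations, with probability tending to one, for all $i$ and all arguments,
$$q_i/\varphi\le\exp\{L(\sqrt\kappa+\alpha+o(1))^2+O(\sqrt{\log p})\}\le(p/k)^{1-\alpha}.$$
Here we used $\sqrt\kappa+\alpha=1-\alpha$. Put $\pi=(k/p)^{1-\alpha}/(2m)$. We can then write
$$\varphi=\sum_i\pi q_i+\pi_0q_0,$$
where $\pi_0\ge1/2$ and $q_0$ is a density. One can sample from $q_0$ by rejection from $\varphi$.

A null column may thus be generated as follows. Choose a type, equal to $i$ with probability $\pi$ and to 0 with probability $\pi_0$. Draw the first three entries from the density of that type, and let the others be standard normal. Put
$$d=\lceil k(p/k)^{\alpha/2}\rceil.$$
The number $N_i$ of null columns of type $i\ne0$ is binomial, with mean of order $k(p/k)^\alpha/m$. Hence, with probability tending to one, $N_i\ge d$ for all such $i$.

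*Step 5. The reduction.* Take an instance of the problem in Hypothesis S with dimension $d$, sparsity $k_0$, $N=2n$ and unknown spike $\mathbf v$. By (A3) and (A4), these parameters are in the range of the hypothesis, and $p$ is polynomial in $d$.

Mixing an observation with an independent standard normal vector produces a draw from $N(0,I+\theta\mathbf v\mathbf v^{\mathsf T})$, for any chosen $\theta\in[-\theta_-,\theta_+]$. Do this for each nonzero eigenvalue of $\Gamma_2-I$, and use standard normal vectors for the zero eigenvalues. Combine the results using the eigenvectors of $\Gamma_2$. In this way we obtain $n-3$ independent rows with law
$$N(0,\ I+(\Gamma_2-I)\otimes\mathbf v\mathbf v^{\mathsf T}).\tag{5.10}$$

Now generate $\mathbf y$, the revealed columns and the two rotations as in Steps 2 and 3. This does not involve $\mathbf v$, and it determines the densities $q_i$. For each group $i$, form $d$ *candidate* columns. Their first three entries are drawn independently from $q_i$, and their other entries come from block $i$ of (5.10).

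The candidates indexed by the support of $\mathbf v$ have exactly the joint law of the hidden columns. The other $d-k_0$ candidates in block $i$ are independent null columns of type $i$. Draw the multinomial counts $N_i$, and generate the null columns still needed to reach these counts. Finally, undo the rotations and permute all columns at random.

This takes polynomial time. The output, jointly with the locations of the signal groups, is within $o(1)$ in total variation of the modified law.

Apply the estimator to the output. Let $\widehat{\boldsymbol\beta}^{[i]}\in\mathbb R^d$ collect its entries on the candidates in block $i$, and compute
$$\mathbf u=m^{-1/2}\sum_ig_i\widehat{\boldsymbol\beta}^{[i]}.$$
Then $\|\mathbf u\|\le C\|\widehat{\boldsymbol\beta}\|$. Separating the hidden and revealed columns gives
$$\widehat{\boldsymbol\beta}^{\mathsf T}\Sigma\boldsymbol\beta_0=\sqrt{k_0/k_1}\;\mathbf u^{\mathsf T}\mathbf v+O(\sqrt{k_2/k_1})\|\widehat{\boldsymbol\beta}\|.$$
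Hypothesis S says that $\mathbf u^{\mathsf T}\mathbf v=o_P(1)\|\mathbf u\|$. This proves (5.7), and hence Theorem 2.

For Theorem 4, use the same construction with $m=1$, $h'=a$, $g=\phi a$, $\Gamma=\phi$ and $\kappa=1/\varrho$. The constraints (3.2) hold by (3.4). Since $\Gamma_1\le1$, we can take $\theta_+=0$. Applying (5.7) to $\widehat{\boldsymbol\beta}=\mathbf 1_{\widehat S}/\sqrt k$ gives $\phi a|\widehat S\cap S|/k=o_P(1)$. □

5.4. *Proof of Theorem 3.* Define $\mathbf b^t$ by (5.3), now with $w_j^t=(\lambda-\mu|b_j^t|)_+$. Put $\mathbf h^t=\boldsymbol\beta_0-\mathbf b^t$ and $r_t=ME(\mathbf b^t)$. The KKT conditions give
$$r_{t+1}\le\sum_jw_j^t(|\beta_{0j}|-|b_j^{t+1}|)\le\sum_{j\in S}w_j^t|h_j^{t+1}|.$$
For $j\in S$ we have $w_j^t\le\min(\lambda,\mu|h_j^t|)$, because $|\beta_{0j}|\ge\lambda/\mu$. Since $\phi\|\mathbf h^t\|^2\le r_t$, it follows that
$$r_{t+1}\le k\lambda^2/\phi\le\phi a^2,\qquad r_{t+1}\le(1-c)^2r_t.\tag{5.11}$$
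Moreover,
$$(2kL/n)(\sigma^2+\phi a^2)\to\varrho\phi^2a^2<(1-c)^4k\lambda^2.\tag{5.12}$$
So (5.2) holds at every step. As in Section 5.2, each step adds $O(k)$ indices to the support. The weights are Lipschitz functions of the previous iterate, so Lemma 2 and induction give $\|\boldsymbol\beta^{(t)}-\mathbf b^t\|=o_P(1)$ for each fixed $t$.

By (5.11), for any $\eta>0$ there is a constant $T$ such that $\|\boldsymbol\beta^{(T)}-\boldsymbol\beta_0\|\le\eta$ with probability tending to one. Each misclassified index contributes at least $a^2/(4k)$ to the squared norm. This proves (a).

For (b), condition on $\mathbf X$. By Lemma 1, the smallest eigenvalue of $\mathbf X_S^{\mathsf T}\mathbf X_S/n$ exceeds $\phi/2$ with probability tending to one. Since $\log p=o(n)$, all columns have squared norm at most $(1+o_P(1))n$. Let $\mathbf z=\mathbf X^{\mathsf T}(\mathbf y-\mathbf X\widehat{\boldsymbol\beta}^{o})/n$, so that $\mathbf z_S=0$. Normal tail bounds give
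$$\|\widehat{\boldsymbol\beta}^{o}-\boldsymbol\beta_0\|_\infty=O_P(\sigma\sqrt{\log k/n})=o_P(\beta_{\min}),\qquad\|\mathbf z\|_\infty\le(1+o_P(1))\sigma\sqrt{2\log p/n}.$$
In view of (5.12) and $L\sim\log p$, with probability tending to one,
$$\min_{j\in S}\mu|\widehat\beta_j^{o}|\ge(1+c/2)\lambda,\qquad\|\mathbf z\|_\infty\le(1-c)\lambda.\tag{5.13}$$

Put $\mathbf u=\boldsymbol\beta^{(t)}-\widehat{\boldsymbol\beta}^{o}$ and $\mathbf v=\boldsymbol\beta^{(t+1)}-\widehat{\boldsymbol\beta}^{o}$, and let $\hat w_j$ be the weights in (2.2). The KKT conditions imply
$$\|\mathbf X\mathbf v\|^2/n\le\sum_{j\in S}\hat w_j|v_j|+\sum_{j\notin S}(|z_j|-\hat w_j)|v_j|.$$
On the event (5.13), $\hat w_j\le(\mu|u_j|-c\lambda/2)_+$ for $j\in S$, and $|z_j|-\hat w_j\le\mu|u_j|-c\lambda$ for $j\notin S$. Hence
$$\|\mathbf X\mathbf v\|^2/n+(c\lambda/2)\|\mathbf v_{S^c}\|_1\le\|(\mu|\mathbf u|-c\lambda/2)_+\|\,\|\mathbf v\|.\tag{5.14}$$

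If $\|\mathbf u\|\le\eta$, then (5.14) gives $\|\mathbf v_{S^c}\|_1\le C\eta\sqrt k\|\mathbf v\|$. For a small enough constant $\eta$, Lemma 1 then yields $\|\mathbf X\mathbf v\|^2/n\ge(1-c/2)\phi\|\mathbf v\|^2$. This holds on a single event for all $t$. Therefore
$$\|\mathbf v\|\le\frac{1-c}{1-c/2}\|\mathbf u\|,$$
and $\mathbf v=0$ as soon as $\mu\|\mathbf u\|\le c\lambda/2$.

Since $\|\widehat{\boldsymbol\beta}^{o}-\boldsymbol\beta_0\|=o_P(1)$, the proof of (a) shows that $\|\mathbf u\|\le\eta$ after a constant number of steps. As $\lambda$ is of order $k^{-1/2}$, another $O(\log k)$ steps reach $\widehat{\boldsymbol\beta}^{o}$, and the iterates stay there. □

5.5. *Proof of Proposition 1.* Put $c_0=1-(1+\eta)\theta_->0$. After division by $\sqrt{c_0}$, the data matrix can be written as $\mathbf Y+\mathbf Z$, where $\mathbf Z$ is standard normal and independent of $(\mathbf Y,\boldsymbol\xi)$. Given $\boldsymbol\xi$, the rows of $\mathbf Y$ are independent and centered normal. Row $i$ has covariance $\{(1-c_0)I+\theta_i\mathbf v\mathbf v^{\mathsf T}\}/c_0$, with $\theta_i\in\{-\theta_-,\theta_+\}$.

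For such an additive model, Theorem 2.2 of [24] states that every polynomial of degree at most $D$ satisfies
$$(E[F\xi_1])^2\le EF^2\sum_{|\gamma|\le D}\chi_\gamma^2/\gamma!.$$
Here $\gamma$ ranges over multisets of matrix positions, and $\chi_\gamma$ is the joint cumulant of $\xi_1$ and the entries of $\mathbf Y$ listed in $\gamma$. The empty multiset contributes $\rho^2$.

Condition on $\boldsymbol\xi$ and apply the law of total cumulance (Brillinger [7]). It shows that $\chi_\gamma=0$ unless the positions in $\gamma$ can be paired within rows. If $|\gamma|=2e>0$, then $\chi_\gamma$ is a sum, over at most $D^e$ pairings, of terms
$$\prod_{l=1}^e(\theta_{i_l}/c_0)\cdot\operatorname{cum}(\xi_1,v_{j_1}v_{j_1'},\dots,v_{j_e}v_{j_e'}).$$
The constant part of the covariance does not affect these joint cumulants.

Replace $\mathbf v$ by $\boldsymbol\xi/\sqrt k$. The two differ with probability at most $e^{-k/C}$, so each $\chi_\gamma$ changes by at most $(CD)^{CD}e^{-k/C}$. There are at most $(2Nd+1)^D$ multisets. For $D\le\sqrt k$, the sum of the squared changes is $o(\rho^2)$.

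After this replacement, a term vanishes by independence unless the edges $\{j_l,j_l'\}$ form a connected graph containing 1. If that graph has $b$ vertices, then $b\le e+1$. The formula for cumulants in terms of moments gives
$$|\chi_\gamma|\le(CD)^{Ce}k^{-e}\rho^b.$$
At most $e$ rows occur in $\gamma$, so there are at most $(2N)^ed^{b-1}D^{4e}$ such multisets. Since $d\rho^2=k^2/d$, the nonempty multisets contribute at most
$$\rho^2\sum_{e\ge1}\sum_{b=1}^{e+1}(CD)^{Ce}\Big(\frac N{k^2}\Big)^e\Big(\frac{k^2}d\Big)^{b-1}\le\rho^2\sum_{e\ge1}\Big\{\frac{2(CD)^CN}{\min(d,k^2)}\Big\}^e.$$
Now $N/\min(d,k^2)\le k^{-c}$. So the right-hand side is $o(\rho^2)$ when $D\le k^{c'}$ and $c'$ is small. □

**6. Discussion.** The LLA algorithm was proposed as an inexpensive substitute for a difficult optimization. We have shown that, under Hypothesis S, its first-order guarantees in the sparse Gaussian linear model cannot be improved by any efficient method. This holds for the model error under every distribution of coefficient sizes, and for the sample size and signal strength needed in variable selection.

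The results have several limitations. The lower bounds are conditional, and we have not derived Hypothesis S from the planted clique conjecture. Except when $\phi=M=1$, they use the fact that $\Sigma$ is unknown. Theorem 1 needs a strongly concave penalty, and does not assert optimality of SCAD with its default parameters. The threshold $n^*$ is shown to be sharp for the exact oracle property only when $\log k=o(\log p)$; for polynomial sparsity it is sharp for almost full recovery. It would be of interest to find the corresponding limits for generalized linear models, and for sparsity proportional to $p$.
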